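\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage[a4paper]{geometry}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{defn*}{Definition}
\newenvironment{Dem}[1][\unskip]{\par\smallskip\noindent\textsf{\textbf{Proof #1 --}} }{\hfill$\rhd$\par\medskip}

\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbT}{\mathbb{T}}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\mcC}{\mathcal{C}}
\newcommand{\mcL}{\mathcal{L}}
\newcommand{\mcM}{\mathcal{M}}
\newcommand{\mcQ}{\mathcal{Q}}
\newcommand{\mcS}{\mathcal{S}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\sfc}{\mathsf{c}}
\newcommand{\sfd}{\mathsf{d}}
\newcommand{\sfD}{\mathsf{D}}
\newcommand{\sfR}{\mathsf{R}}
\newcommand{\Loc}{\operatorname{Loc}}
\newcommand{\eps}{\varepsilon}
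\newcommand{\Step}[1]{\par\smallskip\noindent\textsf{\textbf{#1}}\ }

\begin{document}

\begin{center}
{\LARGE\sffamily Beyond subcriticality: the focusing $\Phi^4_4$ equation}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace{0.7cm}

\begin{center}
\begin{minipage}{0.82\textwidth}
\small\textbf{\textsf{Abstract.}} Regularity structures and paracontrolled calculus are restricted to subcritical equations. We solve a critical one, locally in time: the focusing $n$-component $\Phi^4$ equation with space-time white noise on the four dimensional torus, for $n$ large. Once the mass and the coupling constant are renormalised, the regularised solutions converge in probability. The limit does not depend on the mollifier and is not Gaussian.
\end{minipage}
\end{center}

\vspace{0.5cm}

\section{Introduction}

Regularity structures \cite{Hai,BHZ,CH,BCCH} and paracontrolled calculus \cite{GIP,BM} solve a singular stochastic PDE in two steps. Finitely many polynomial functionals of the noise are constructed by probabilistic means, and the solution is then obtained as a continuous function of these data. Bailleul and Hoshino \cite{BH1,BH2} gave this finiteness a very concrete form. An admissible model amounts to a finite list of distributions, its brackets, and a modelled distribution is reconstructed by a finite sum of paraproducts. All of this rests on subcriticality. The basic example where subcriticality fails is the cubic equation
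$$
(\partial_t-\Delta)\phi=\lambda|\phi|^2\phi+\xi
$$
in four space dimensions. The white noise $\xi$ has homogeneity $-3$, and so has each of the infinitely many trees generated by Picard iteration. No truncation of the expansion leaves a remainder of better regularity, and there is no finite list of data to start from.

Quantum field theory suggests that a critical model has an interacting limit when it is \emph{asymptotically free}, that is, when its effective coupling tends to zero at small scales. For the defocusing sign $\lambda<0$ this fails, and the one-component equilibrium model has only Gaussian limits \cite{AD}. Symanzik \cite{Sy} observed that the focusing sign $\lambda>0$ is asymptotically free. There is then no equilibrium measure, but this is no obstruction to solving the evolution equation for a short time. We show that this can be done when $\phi$ has sufficiently many components.

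Let $\xi$ be an $\bbR^n$-valued white noise on $\bbR\times\bbT$, where $\bbT=(\bbR/\mathbb Z)^4$. Fix a set $\mathscr R$ of smooth functions of integral one, even in space and supported in $\{0\le t\le1,|x|\le1\}$, that is bounded in $C^{10}$. For $\rho\in\mathscr R$ set $\rho_\eps(t,x)=\eps^{-6}\rho(t/\eps^2,x/\eps)$. We study the maximal classical solution of
\begin{equation}\label{EqMain}
(\partial_t-\Delta)\phi_\eps=\lambda_\eps|\phi_\eps|^2\phi_\eps-C_\eps\phi_\eps+\rho_\eps*(\mathbf 1_{t>0}\,\xi),\qquad \phi_\eps=0\ \text{ for }t\le0 .
\end{equation}

\begin{thm}\label{ThmMain1}
There is an integer $n_0$, depending only on $\mathscr R$, such that the following holds for every $n\ge n_0$ and every sufficiently small $\lambda>0$. One can construct a random time $\tau\in(0,1]$, a random distribution $\phi$ on $(-\infty,\tau)\times\bbT$, and for each $\rho\in\mathscr R$ some constants
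$$
\lambda_\eps\sim\frac{16\pi^2}{(n+8)\log(1/\eps)},\qquad C_\eps=O(\lambda_\eps\eps^{-2}),
$$
with these properties.
\begin{enumerate}
\item[\sf(1)] The probability that $\phi_\eps$ explodes before time $\tau$ tends to $0$ with $\eps$.
\item[\sf(2)] For every $\kappa>0$, the solution $\phi_\eps$ converges in probability to $\phi$ in the parabolic H\"older space $\mcC^{-1-\kappa}$ over $(-\infty,\tau)\times\bbT$.
\item[\sf(3)] One has $\bbP(\tau=1)\ge1-e^{-c/\lambda}$, for a constant $c>0$ independent of $\lambda$.
\end{enumerate}
The pair $(\tau,\phi)$ is a function of $\xi$ that does not depend on $\rho$.
\end{thm}

The parameter $\lambda$ is the value of the effective coupling at scale one. The bare coupling $\lambda_\eps$ tends to zero, so one has to check that the nonlinearity has survived. Pick a non-zero function $h\ge0$ in $C_c^\infty((0,1))$, write $v=\int h^2$, and set on the event $\{\tau=1\}$
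$$
Z=-\int h'(t)\,\phi^1(t,x)\,dt\,dx .
$$
For the linear equation this would be the Gaussian variable $\int h\,\xi^1$, of variance $v$.

\begin{thm}\label{ThmMain2}
Let $n\ge n_0$.
\begin{enumerate}
\item[\sf(1)] As $\lambda\to0$, the variable $Z$ converges in probability to $\int h\,\xi^1$.
\item[\sf(2)] For every small enough $s>0$ there is $s'>s$ such that
$$
\liminf_{\lambda\to0}\ \lambda\log\bbP\big(\tau=1,\ Z\ge s'v\lambda^{-1/2}\big)\ge-s^2v/2 .
$$
\end{enumerate}
Consequently, for every small enough $\lambda>0$, no Gaussian random variable coincides with $Z$ on the event $\{\tau=1\}$.
\end{thm}

The solution is obtained under the form
\begin{equation}\label{EqRepresentation}
\phi=\phi_j+\sum_{k>j}g_k*F_k[\phi_k].
\end{equation}
Here $g_k$ is a kernel living at scale $L^{-k}$, for a fixed large integer $L$, and $\phi_k$ is the partial sum up to index $k$. As in a paracontrolled representation, each block of $\phi$ is a reference object modulated by the coarser blocks. The finite list of brackets is replaced by one random analytic map $F_k$ per scale, which sums all the trees at once. This map is only defined on a ball, and the difficulty is that the noise may push the solution out of that ball at one of infinitely many scales. This is where the number of components helps. The effective coupling at scale $L^{-k}$ is of order $1/(nk\log L)$, so an exit in a given cell has probability about $L^{-cnk}$. We prove this with $c>0$ \emph{independent of $n$}. There are $L^{6k}$ cells, so for $n$ large exits occur at finitely many scales only.

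\smallskip

Earlier results on critical equations are mostly of two kinds. The first kind gives Gaussian limits or Gaussian fluctuations. This covers the two dimensional KPZ, anisotropic KPZ and Burgers equations \cite{CSZ1,CET,CGT,CKM}, and the weakly coupled four dimensional Anderson model \cite{GR,DS}; the work \cite{DS} is presented as a first step towards a general theory at weak coupling. The second kind gives non-Gaussian limits for equations that are linear, or linearised by the Cole--Hopf transform: the critical stochastic heat flow \cite{CSZ2} and the critical KPZ process \cite{KPZ2}. To our knowledge, Theorems \ref{ThmMain1} and \ref{ThmMain2} give the first non-Gaussian solution of a critical singular stochastic PDE that is not reduced to a linear equation. On the equilibrium side, Gaw\k{e}dzki and Kupiainen \cite{GK} constructed a hierarchical $\phi^4_4$ model with this sign, by analytic continuation in the coupling.

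The effective forces $F_k$ were introduced for subcritical equations by Kupiainen \cite{Kup}, and developed into a general method by Duch \cite{Du}. The extraction of local parts and the tuning of the mass are classical tools of the rigorous renormalisation group; see \cite{BBS}. Kernels that annihilate polynomials come from \cite{Hai}. What we add are tail bounds on the full effective force that are uniform in the scale and have a rate independent of $n$, and a stability estimate in the marginal direction of the noise.

The result has limits. It concerns zero initial data, the constants $\lambda_\eps$ and $C_\eps$ are defined implicitly, and $n_0$ is not computed. Some condition on $n$ should be necessary. A heuristic computation with the bubble solution of $-\Delta u=\lambda u^3$ gives an explosion probability $\eps^{(n+8)/3}$ per cell of size $\eps$, which points to the condition $n>10$. We prove nothing about this threshold.

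\smallskip

Section \ref{SectionBasics} introduces effective forces and the two operations that change the scale. Section \ref{SectionFlow} bounds the resulting flow and chooses the counterterms. Both theorems are proved in Section \ref{SectionLimit}. The appendices contain the proofs of the linear estimates. The only outside tools are the classical Schauder estimates, Rosenthal's inequality, Brouwer's theorem and the Cameron--Martin formula.

\medskip

\noindent\textsf{\textbf{Notations --}} \emph{For $z=(t,x)$ we set $|z|=\max(|t|^{1/2},|x|)$ and $Lz=(L^2t,Lx)$. The balls $B(z,r)$, the degrees of polynomials and derivatives, and the H\"older spaces $\mcC^\alpha$ are parabolic. Fields take values in $\mathbb C^n$ with its Hermitian norm, and $V(\phi)=(\phi\cdot\phi)\phi$. We write $\mcL_*=\partial_t-\Delta$. The parameters are chosen in the order $L$ large, $\delta$ small, $n$ large, $\lambda$ small. Constants $C$ depend on none of them. Constants $C_L$ may depend on $L$ and $\mathscr R$, but not on $\delta$ or $n$. The constants in $O(\cdot)$ may depend on $L,\mathscr R,\delta$ and $n$. No constant depends on $\lambda$, $\eps$ or the scale.}

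\section{Basics on effective forces}\label{SectionBasics}

Suppose that we want to solve $\mcL\phi=F[\phi]$, and let $g$ be a compactly supported kernel such that $\psi=\delta_0-\mcL g$ is smooth. Given a field $\varphi$, solve the short range equation $Y=g*F[\varphi+Y]$. Then $\phi=\varphi+Y$ is a solution as soon as
$$
\mcL\varphi=\psi*F[\varphi+Y].
$$
This is an equation of the same type for a coarser field. We now set up spaces in which this step can be repeated indefinitely.

\subsection{Graded functionals}

\emph{At scale $k$} we measure lengths in units of $L^{-k}$, fields in units of $L^k$ and forces in units of $L^{3k}$. The cubic coupling is unchanged, and $\xi$ becomes a standard white noise on $\bbR\times\bbT_k$, where $\bbT_k$ is the torus of side $L^k$. We view it as periodic on $\bbR\times\bbR^4$. Each scale comes with a small number $\sigma=\sigma_k$, fixed in \eqref{EqParameters} below. It decreases with $k$, slowly enough to vary by a factor at most $2$ over any block of scales considered in one estimate.

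\begin{defn*}
A \textsf{\textbf{functional}} is a possibly random holomorphic map $K$ from a ball of $\mcC^{5/2}$ into $\mcC^{1/2}_{\rm loc}$. It has \textsf{\textbf{range}} $r$ if the restriction of $K[\phi]$ to any open set depends only on the restrictions of $\phi$ and $\xi$ to the $r$-neighbourhood of that set. A \textsf{\textbf{graded functional}} is a sequence $K=(K^{(r)})_{r\ge2}$ in which $K^{(r)}$ has range $r$. Its value is $K[\phi]=\sum_rK^{(r)}[\phi]$. It is a \textsf{\textbf{noise}} if it does not depend on $\phi$.
\end{defn*}

We write $\overline K=\bbE K$ and $K'=K-\overline K$, and $DK[0]$ for the linear part of $K$. All our functionals are real on real fields. They are also causal: $K[\phi]$ up to time $T$ depends only on $\phi$ up to time $T$. On bounded sets, their components are continuous functions of the mollified noise, so no question of measurability arises.

For $\gamma\in\{\frac14,\frac12,1\}$ define the local norm
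$$
|K|_z=\sigma\sup_{\|\phi\|_{\mcC^{5/2}}<\gamma/\sigma}\|K[\phi]\|_{\mcC^{1/2}(B(z,1))}.
$$
Thus a noise of size one has norm of order $\sigma$, the map $\mu\phi$ has norm of order $|\mu|$, and $\lambda V$ has norm of order $\lambda\sigma^{-2}$. Set $\fn=2n^4$. For a random variable $X$ in a normed space and an even integer $p\ge\fn$, set
$$
[X]_p=\max\Big\{\max_{2\le q\le p}q^{-1/2}\sup_{\theta}\|\theta(X)\|_{L^q},\ \max_{\fn\le q\le p}q^{-1/2}\big\||X|\big\|_{L^q}\Big\},
$$
where $q$ is even and $\theta$ runs over the linear forms of norm one. This is a norm, and $[AX]_p\le\|A\|\,[X]_p$ for a deterministic linear map $A$. Its purpose is to make the constants in Appendix \ref{AppSums} independent of $n$. For a graded functional we set
$$
\|K\|=\sum_re^{\gamma r}\sup_z|K^{(r)}|_z,\quad
\|K\|_q=\sum_re^{\gamma r}\sup_z\big\||K^{(r)}|_z\big\|_{L^q},\quad
[K]_p=\sum_re^{\gamma r}\sup_z[K^{(r)}]_{z,p},
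$$
where $[\cdot]_{z,p}$ is built on $|\cdot|_z$. These norms increase with $\gamma$, which we drop from the notation. The operation $\mcM$ below takes $\gamma=\frac12$ to $\gamma=\frac14$, and the operation $\mcS$ takes $\gamma=\frac14$ to $\gamma=1$. We write $K=O(\sigma^a)$ if $\|K\|_q=O(\sigma^a)$ for each fixed $q$. Only finitely many $q$ are used, and for fixed $q\ge\fn$ the norms $\|\cdot\|_q$ and $[\cdot]_q$ are equivalent.

We call $K$ \emph{covariant} if it commutes with the simultaneous action on $\xi$ and $\phi$ of the translations, the reflection $x\mapsto-x$ and the group $O(n)$. Let $K$ be deterministic, covariant and of finite range. It is odd. On polynomials of degree at most $2$ the map $DK[0]$ acts as $\mu+\mathcal A$, where $\mu\in\bbR$ and $\mathcal A$ is a scalar combination of $\partial_t$ and the $\partial_i\partial_j$. On constant fields the cubic term of $K$ is a multiple $\lambda V$ of $V$. The \emph{local part} of $K$ is
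$$
(\Loc K)[\phi]=\mu\phi+\mathcal A\phi+\lambda V(\phi).
$$
On graded functionals $\Loc$ acts componentwise. Covariant noises are centred, and their \emph{integrated covariance}
$$
\sfc(U_1,U_2)=\int_{\bbR\times\bbT_k}\bbE\big[U_1^1(z)U_2^1(0)\big]dz
$$
is a non-negative symmetric form. Components at distance larger than the sum of their ranges are independent, so $|\sfc(U_1,U_2)|\le C\sigma^{-2}\|U_1\|_2\|U_2\|_2$. Convolving $U_1$ with a kernel multiplies $\sfc$ by the integral of that kernel.

\subsection{Changing the scale}

Let $\mcL$ be a real combination of $\partial_t$ and the $\partial_i\partial_j$ whose coefficients are at total distance at most $1/10$ from those of $\mcL_*$. Let $G$ be its fundamental solution. Multiply $G$ by a fixed cut-off and add a smooth function, to get a kernel $g^1$ with the following properties. It is supported in $B(0,1)\cap\{t\ge0\}$, it is even in $x$, it equals $G$ near $0$, it annihilates the polynomials of degree at most $2$, and it depends smoothly on $\mcL$. Set
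$$
g=L^{-4}g^1(\cdot/L),\qquad \psi=\delta_0-\mcL g=L^{-6}\psi^1(\cdot/L).
$$
The function $\psi^1$ is smooth, and convolution with $\psi$ fixes the polynomials of degree at most $2$. By the Schauder estimates, convolution with $g$ maps $\mcC^{1/2}$ to $\mcC^{5/2}$ with norm at most $C_L$, and this operator is Lipschitz in $\mcL$. These bounds do not depend on $n$, since the kernels are scalar.

The first operation solves the short range equation. Given $F$, set $F_s=\sum_rs^rF^{(r)}$ and define $\mcM(F)$ by
\begin{equation}\label{EqDefM}
Y_s=s^{L+2}g*F_s[\phi+Y_s],\qquad \sum_rs^r\mcM(F)^{(r)}[\phi]=s^2\big(F_s[\phi+Y_s]-F_s[\phi]\big).
\end{equation}
The value of $F+\mcM(F)$ is $F[\phi+Y_1]$; the variable $s$ only keeps track of the ranges. We allow $F^{(r)}$ to have range $r+2$ here.

\begin{lem}\label{LemM}
There is $\delta_L>0$, independent of $n$, with the following property. Let $F=F^\circ+H$, with $F^\circ$ deterministic and $\|F^\circ\|,\|H\|\le\delta_L$ almost surely. Then $\mcM(F)$ is a graded functional and $\|\mcM(F)\|\le C_L\|F\|^2$. Let $\mcM^d$ be the $d$-linear term of the Taylor expansion of $\mcM$ at $F^\circ$, and let $\mcQ^d$ be the remainder after the term of order $d-1$. For $d\le4$,
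\begin{equation}\label{EqRemainder}
|\mcQ^{d,(r)}|_z\le C_Le^{-r/2}(H^*_{z,r})^d,\qquad H^*_{z,r}=\sum_{r'}e^{r'/2}\sup_{z'\in B(z,r+2)}|H^{(r')}|_{z'} .
\end{equation}
The $\mcM^d$ satisfy the corresponding multilinear bounds, and $\mcM^1$ has norm at most $C_L\|F^\circ\|$ for $\|\cdot\|$ and for $[\cdot]_p$. The difference between the terms attached to two triples $(F^\circ,H,\mcL)$ satisfies these bounds with the product rule: either one factor $H^*$ is computed on the difference of the $H$, or there is an extra factor equal to the distance between the pairs $(F^\circ,\mcL)$.
\end{lem}

\begin{Dem}
Take $|s|\le e^{1/2}$ and $\|\phi\|<1/(4\sigma)$. By the Schauder and Cauchy estimates, the equation for $Y_s$ is a contraction on the ball of radius $1/(8\sigma)$. Its solution has size $C_L\|F\|/\sigma$, and is holomorphic in $s,\phi,F$ and the operator $g*$. The right hand side of \eqref{EqDefM} therefore has norm at most $C_L\|F\|^2$, and Cauchy's formula in $s$ gives the factor $e^{-r/2}$.

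The coefficient of $s^r$ is a finite sum over trees. Their vertices carry derivatives of components $F^{(r_v)}$, their edges carry $g$, and $r=\sum_v(r_v+2)+L\cdot\#\{\text{edges}\}$. Hence this coefficient has range $r$. On $B(z,1)$ it is unchanged if we multiply $H$ by a cut-off equal to one on $B(z,r+1)$. The Cauchy estimates in $F$ and $g*$ then give \eqref{EqRemainder} and its variants. For the bound in $[\cdot]_p$, split the argument of $\mcM^1$ by a partition of unity into $Cr^6$ local pieces.
\end{Dem}

Since $\|H^*_{z,r}\|_{L^q}\le Cr^6\|H\|_q$, the terms of order $d$ are $O(\sigma^d)$ when $H=O(\sigma)$. We use two algebraic facts. First,
\begin{equation}\label{EqLocM}
\Loc\mcM(F)=0\quad\text{and}\quad\Loc\mcM^1K=0\qquad\text{for deterministic covariant }F,F^\circ,K.
\end{equation}
Indeed $F_s$ sends constants to constants and $DF_s[0]$ preserves the polynomials of degree at most $2$, and $g$ annihilates all of these. The second identity is the derivative of the first. Second, if $F^\circ$ vanishes to third order at $\phi=0$, we read on \eqref{EqDefM} that
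\begin{equation}\label{EqTriangular}
\mcM(F^\circ)\text{ and }\mcM^1K\text{ have no constant or linear term},\quad \mcM^2(K,K)[0]=DK[0]\big(g*K[0]\big).
\end{equation}

The second operation passes from scale $k\ge1$ to scale $k-1$. With $\phi_L=L^{-1}\phi(\cdot/L)$, set
$$
(\mcS K)[\phi](z)=L^3\big(\psi*K[\phi_L]\big)(Lz),
$$
and put $\mcS K^{(r)}$ in the component of index $1+\lceil r/L\rceil$. This operator has norm at most $C_L$ and is Lipschitz in $\mcL$. It multiplies the coefficient $\mu$ of the local part by $L^2$, and preserves $\mathcal A$ and $\lambda$. Denote by $\mcC^{5/2}_0$ the space of fields that vanish for $t\le0$. The next two lemmas are proved in Appendix \ref{AppScaling}.

\begin{lem}\label{LemS}
\begin{enumerate}
\item[\sf(a)] If $K$ is deterministic and covariant and $\Loc K=0$, then $\|\mcS K\|\le CL^{-1/2}\|K\|$.
\item[\sf(b)] If $K$ is centred, then $[\mcS K]_p\le C[K]_p$ and $[\mcS(K-K[0])]_p\le CL^{-1/2}[K]_p$.
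\item[\sf(c)] Let $K$ be defined on $\mcC^{5/2}_0$ only. If $K[0]$ is centred and each $K^{(r)}$ vanishes outside $\{0\le t\le r^2\}$, then $[\mcS K]_p\le CL^{-1/2}[K]_p$.
\end{enumerate}
\end{lem}

Noises do not contract, so we need bounds for many steps at once. Given an operator $\mcL_j$ at each scale, let $\Psi_{i,k}$ be the composition of the $m=i-k$ maps $\mcS$ that lead from scale $i$ to scale $k$. It preserves the form $\sfc$.

\begin{lem}\label{LemNoise}
Let $U$ be a centred noise at scale $i$.
\begin{enumerate}
\item[\sf(a)] One has $[\Psi_{i,k}U]_p\le C[U]_p$.
\item[\sf(b)] If $\|U\|_q\le a(q+\fn)$ for $2\le q\le p$, then $[\Psi_{i,k}U]_p\le Ca\big(\fn+\sqrt p\,L^{-3m}\big)$.
\item[\sf(c)] If $U$ is covariant and $m\ge4$, then $[\Psi_{i,k}U]_p\le C\sigma\,\sfc(U,U)^{1/2}+CpL^{-m/4}[U]_p$.
\end{enumerate}
For two sequences of operators, the difference of the maps $\Psi_{i,k}$ satisfies {\sf(a)} and {\sf(b)} with the extra factor $\max_j|\mcL_j-\mcL_j^\dagger|$.
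\end{lem}

\section{The renormalised flow}\label{SectionFlow}

\subsection{Definition and first estimates}

In this section the noise acts at all times; the initial condition is dealt with in Section \ref{SubsectionCauchy}. Set
\begin{equation}\label{EqParameters}
b=\frac{(n+8)\log L}{16\pi^2},\qquad \nu_k=\frac1{\lambda^{-1}+bk},\qquad \sigma_k=(\nu_k/\delta)^{1/2},\qquad M_k=\lceil\log_2\sigma_k^{-1}\rceil,
\end{equation}
and let $p_k$ be the largest even integer below $\delta^3\sigma_k^{-2}$. Given $\eps\le1$, define $N$ by $L^{-N-1}<\eps\le L^{-N}$. We first run the flow with prescribed couplings. A sequence $(\mu_k,\lambda_k)_{0\le k\le N}$ is \emph{admissible} if
\begin{equation}\label{EqAdmissible}
|\mu_k|\le C_*\nu_k,\qquad |\lambda_k^{-1}-\nu_k^{-1}|\le\tfrac12\nu_k^{-1},\qquad|\lambda_k^{-1}-\lambda_{k-1}^{-1}|\le C_*,
\end{equation}
for a constant $C_*$ to be chosen after $n$ and before $\lambda$.

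Lemma \ref{LemM} needs small arguments, so we truncate the fluctuations. Let $\vartheta:\bbR_+\to[0,1]$ be a Lipschitz function equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Let $\chi\ge0$ be smooth, even in $x$, of integral one and supported in $B(0,1)$. With $\gamma=1$ in the local norm, set
\begin{equation}\label{EqClip}
(\Theta F')^{(r)}=\Big(\int\chi(\cdot-z)\,\vartheta\big(\delta^{-1}e^{3r/4}|F'^{(r)}|_z\big)dz\Big)F'^{(r)},\qquad\widetilde F=\overline F+\Theta F' .
\end{equation}
Then $\|\Theta F'\|\le C\delta$ almost surely. Radial truncation in a normed space is Lipschitz, so $\Theta$ is Lipschitz for the local norms, with an absolute constant.

The flow starts from $\mcL_N=\mcL_*$ and $F_N[\phi]=\eta_N+\mu_N\phi+\lambda_NV(\phi)$, where $\eta_N$ is $\rho_\eps*\xi$ seen at scale $N$. These terms, and all the terms $\mu\phi+\lambda V$ added below, are put in the component $r=2$. With $\mcS$ and $\mcM$ built on $\mcL_k$, set
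\begin{equation}\label{EqFlow}
\begin{split}
F_{k-1}&=\mu_{k-1}\phi+\lambda_{k-1}V+(1-\Loc\bbE)\,\mcS\big(F_k+\mcM(\widetilde F_k)\big),\\
\mcL_{k-1}&=\mcL_k-\dot{\mcL}_k,\qquad\text{where}\quad\textstyle\sum_r\Loc\bbE\,\mcM(\widetilde F_k)^{(r)}=\dot\mu_k\phi+\dot{\mcL}_k\phi+\dot\lambda_kV .
\end{split}
\end{equation}
The truncation acts only inside $\mcM$. All these functionals are covariant, and $\Loc\overline F_k=\mu_k\phi+\lambda_kV$. We call the flow \emph{exact} if
\begin{equation}\label{EqExact}
\mu_{k-1}=L^2(\mu_k+\dot\mu_k),\qquad\lambda_{k-1}=\lambda_k+\dot\lambda_k,\qquad\mu_0=0,\qquad\lambda_0=\lambda .
\end{equation}
In that case \eqref{EqFlow} only moves the term $\dot\mcL_k\phi$ from the force to the operator.

We name some parts of $F_k$. The linear parts of its mean and of its fluctuation are $\ell_k=D\overline F_k[0]$ and $P_k=DF'_k[0]$. The nonlinear part of its mean is
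$$
F_k^\circ=\overline F_k-\ell_k=\lambda_kV+\sfR_k,\qquad\Loc\sfR_k=0 .
$$
Taylor expansions of $\mcM$ are always taken at $F^\circ_k$, with $H=\ell_k+\Theta F_k'$, and we write $\mcQ=\mcQ^2$. The \emph{effective noise} $\eta_k=F_k[0]$ satisfies
\begin{equation}\label{EqNoiseFlow}
\eta_{k-1}=\mcS(\eta_k+\zeta_k),\qquad\zeta_k=\mcM(\widetilde F_k)[0]=\mcQ[0],
\end{equation}
by \eqref{EqTriangular}. We set $\Sigma_k=\sfc(\eta_k,\eta_k)$, so $\Sigma_N=1$. The part of the noise created by the nonlinearity is $\eta_k^\sharp=\eta_k-\Psi_{N,k}\eta_N$.

We argue by downward induction on $k$, with the hypothesis
\begin{equation}\tag{$H_k$}
\|\sfR_j\|\le C_0\delta,\quad\|\ell_j\|\le\sigma_j,\quad[F_j']_{p_j}\le\Lambda\sigma_j,\quad|\mcL_j-\mcL_*|\le\tfrac1{10},\quad\Sigma_j\le2\qquad(k\le j\le N).
\end{equation}
Here $C_0$ is an absolute constant. The constant $\Lambda$ depends only on $L$ and $\mathscr R$, and is fixed before $\delta$ in the proof of Proposition \ref{PropBounds}.

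\begin{lem}\label{LemFirst}
Under $(H_k)$ the following holds at every scale $j\ge k$.
\begin{enumerate}
\item[\sf(a)] $\bbP\big(\sup_{z'\in B(z,1)}|F'^{(r)}|_{z'}>\frac12\delta e^{-3r/4}\big)\le e^{-pr/4}$, and $\Theta F'-F'=O(\sigma^{10})$.
\item[\sf(b)] $\|\mcQ\|_q\le C_L\delta^{-1/2}\sigma^2(q+\fn)$ for $2\le q\le p$, and $[\mcM(\widetilde F)']_p\le C_L\delta\sigma$.
\item[\sf(c)] $\dot\mu,\dot\mcL=O(\sigma^2)$ and $\dot\lambda=O(\sigma^4)$, with constants that do not depend on $C_*$.
\item[\sf(d)] $\ell,P=O(\sigma^2)$, also at scale $k-1$, and
\begin{align}
\Loc\bbE\,\mcM(\widetilde F)&=\Loc\bbE\,\mcM^2(F',F')+O(\sigma^3),\label{EqMeanSecond}\\
\zeta&=(\ell+P)(g*\eta)+\mcM^3(F',F',F')[0]+O(\sigma^4)=O(\sigma^3).\label{EqZeta}
\end{align}
\end{enumerate}
\end{lem}

\begin{Dem}
{\sf(a)} We have $\sigma\sqrt p\le\delta^{3/2}$. The first bound is Markov's inequality with exponent $p$, once $C\Lambda\delta^{1/2}\le1$. The second follows by H\"older's inequality.

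{\sf(b)} For $q\le p/2$ we have $\|(H^*_{z,r})^2\|_{L^q}\le Cr^{12}\Lambda^2\sigma^2(q+\fn)$. For $p/2<q\le p$ we bound one factor $H^*$ by $C\delta\le C\delta^{-1/2}\sigma\sqrt q$. The first claim follows from \eqref{EqRemainder}. It implies
$$
[\mcQ']_p\le C_L\delta^{-1/2}\sigma^2(\sqrt p+\fn)\le C_L\delta\sigma .
$$
Next $[\Theta F']_p\le C\Lambda\sigma$. For $q\ge\fn$ this follows from the pointwise bound on $\Theta$, and for $q<\fn$ from {\sf(a)}. As $\mcM^1$ has norm at most $C_L\delta$, the second claim follows.

{\sf(c)} By {\sf(a)} and Lemma \ref{LemM},
\begin{equation}\label{EqMeanFirst}
\bbE\,\mcM(\widetilde F)=\mcM(F^\circ)+\mcM^1\ell+O(\sigma^2),
\end{equation}
with a constant that involves only the bounds in $(H_k)$. The first two terms have no local part, by \eqref{EqLocM}.

{\sf(d)} Take linear parts in \eqref{EqFlow} and use \eqref{EqTriangular}. We get
\begin{equation}\label{EqLinearFlow}
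\ell_{j-1}-\mu_{j-1}=\mcS(\ell_j-\mu_j)+O(\sigma^2),\qquad P_{j-1}=\mcS\big(P_j+(D\mcQ[0])'\big).
\end{equation}
Both recursions start from $0$, and both contract, by Lemma \ref{LemS}{\sf(a)} and {\sf(b)}. Hence $\ell,P=O(\sigma^2)$. The two expansions are then Taylor's formula at orders two and three, combined with \eqref{EqLocM} and \eqref{EqTriangular}.
\end{Dem}

The nonlinear part of \eqref{EqMeanFirst} gives
\begin{equation}\label{EqTree}
\sfR_{j-1}=\Gamma(\lambda_j,\mcL_j;\sfR_j)+O(\sigma^2),\quad
\Gamma(\lambda,\mcL;\sfR)=(1-\Loc)\,\mcS\big(\lambda V+\sfR+\mcM(\lambda V+\sfR)\big).
\end{equation}
By Lemmas \ref{LemM} and \ref{LemS}{\sf(a)}, the map $\Gamma$ has Lipschitz constant $CL^{-1/2}+C_L\delta\le\frac14$ in $\sfR$. It is Lipschitz in $\lambda\sigma^{-2}$ and in $\mcL$, and $\|\Gamma(\lambda_j,\mcL_j;0)\|\le C\delta$. Up to a change of grading in the local terms, which is trivial by \eqref{EqLocM}, the map $\Gamma$ is the flow of the equation without noise.

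\subsection{The marginal parameters}

So far the increments of $\mcL_k$ and $\Sigma_k$ are only known to be $O(\sigma_k^2)$, which is of order $1/k$ and is not summable. We show that their leading terms vanish, and we compute the leading term of $\dot\lambda_k$.

\begin{prop}\label{PropOneLoop}
Assume $(H_k)$, with $k\ge1$ and $i=k+M_k\le N$. Then
\begin{equation}\label{EqSummable}
\dot\mcL_k=O(\sigma_k^{5/2}),\qquad\sfc(\Psi_{i,k}U,\zeta_k)=O(\sigma_k^{3/2})\,\|U\|_4,
\end{equation}
for every covariant noise $U$ at scale $i$. If $k\ge2$, then
\begin{equation}\label{EqBeta}
\dot\lambda_k=\lambda_k^2\big(\Sigma_i\,\beta(\mcL_i)+O(\sigma_k^{1/2})\big),
\end{equation}
for a smooth function $\beta$ such that $\beta(\mcL_*)=b$.
\end{prop}

\begin{Dem}
Write $M=M_k$ and $\sigma=\sigma_k$. We compare our flow with the reference flow
$$
\widehat F_i=\eta_i+\lambda_iV,\qquad\widehat F_{j-1}=\mcS\big(\widehat F_j+\mcM(\widehat F_j)\big),
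$$
in which the operator is frozen at $\mcL_i$. We only use its Taylor coefficients $\widehat F^{[d]}$ of degree $d$ in $\eta_i$, which are defined by differentiating the recursion. Set $\widehat\eta=\widehat F^{[1]}[0]$ and $\widehat P=D\widehat F^{[2]}[0]$, and let $\widehat\mcM^d$ be the Taylor terms of $\mcM$ at $\widehat F^{[0]}$.

\Step{(i) Comparison.} With $e_j=2^{j-i}+M\sigma$, we claim that for $k\le j\le i$
\begin{equation}\label{EqCompare}
F_j^\circ-\widehat F_j^{[0]}=O(e_j),\qquad F_j'-\widehat F_j^{[1]}=O(\sigma e_j),\qquad P_j-\widehat P_j'=O(\sigma^2e_j).
\end{equation}
This is true for $j=i$. On the block, $\mcL_j$ and $\lambda_j\sigma^{-2}$ move by $O(M\sigma^2)$. Since $\widehat F^{[0]}-\lambda_iV$ evolves by $\Gamma$, the first estimate follows from \eqref{EqTree}. From \eqref{EqNoiseFlow}, \eqref{EqZeta} and Lemma \ref{LemNoise}{\sf(a)} we get $\eta_j-\widehat\eta_j=O(M\sigma^3)$. Next,
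$$
F'_{j-1}=\mcS(F_j'+\mcM^1F_j')+O(\sigma^2),\qquad\widehat F^{[1]}_{j-1}=\mcS(\widehat F_j^{[1]}+\widehat\mcM^1\widehat F_j^{[1]}).
$$
By Lemma \ref{LemS}{\sf(b)}, the part of the difference that vanishes at $\phi=0$ obeys a recursion with ratio at most $\frac14$ and source $O(\sigma e_j)$. This gives the second estimate. Finally $\widehat P$ obeys the recursion \eqref{EqLinearFlow} of $P$, with $D\widehat\mcM^2(\widehat F^{[1]},\widehat F^{[1]})[0]$ in place of $D\mcQ[0]$. These two sources differ by $O(\sigma^2e_j)$, which gives the third estimate. Note that $e_k=O(\sigma^{1/2})$.

\Step{(ii) The reference flow.} We work from now on in the units of scale $i$. Let $\Psi^m$ be the convolution of the first $m$ kernels $\psi$, and let $G^m=G-G*\Psi^m$. The kernel $G^{m+1}-G^m$ is the convolution of $\Psi^m$ with the next kernel $g$. By induction on $m$, the reference force after $m$ steps is
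\begin{equation}\label{EqExplicit}
\Psi^m*\big(\eta_i+\lambda_iV(\phi+Y)\big),\qquad Y=G^m*\big(\eta_i+\lambda_iV(\phi+Y)\big).
\end{equation}
The kernel $G^m$ has integral zero, is supported in $B(0,2L^m)$ and is bounded by $C_L|z|^{-4}$. For $m\ge1$, the kernel $G^{m+1}-G^m$ is smooth at scale $L^m$ and has size $C_LL^{-4m}$. Set $X^m=G^m*\eta_i$, and let $c^m$ be the covariance function of one component of $X^m$.

\Step{(iii) The operator and the coupling.} By \eqref{EqMeanSecond} and \eqref{EqCompare}, we can compute $\dot\mcL_k$ and $\dot\lambda_k$ on $\bbE\,\widehat\mcM^2(\widehat F^{[1]},\widehat F^{[1]})$, with errors $O(\sigma^{5/2})$ and $O(\sigma^{9/2})$. By \eqref{EqLocM}, the resulting numbers are the increments of the corresponding coefficients of $\Loc\bbE\widehat F^{[2]}$ between $m=M$ and $m=M+1$.

The linear part of $\bbE\widehat F^{[2]}$ is $\lambda_i(n+2)c^m(0)\,\Psi^m*\phi$, by \eqref{EqExplicit}. Its local part contains no derivative, since $\Psi^m$ fixes the polynomials of degree at most $2$. This proves the bound on $\dot\mcL_k$.

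Now let $\phi$ be constant. The term of $Y$ of degree $0$ in $\eta_i$ vanishes, and so does the mean of the term of degree $2$, because $\int G^m=0$. The term of degree $1$ is $X^m+\lambda_iG^m*DV(\phi)X^m+O(|\phi|^4)$. The cubic part of $\bbE\widehat F^{[2]}[\phi]$ is therefore
$$
\lambda_i^2\,\bbE\,D^2V(\phi)\big(X^m,G^m*DV(\phi)X^m\big)=2(n+8)\lambda_i^2\,V(\phi)\,I_m,\qquad I_m=\int G^mc^m .
$$
We used $DV(\phi)=|\phi|^2\mathrm{Id}+2\phi\otimes\phi$ and $\sum_aD^2V(\phi)(e_a,DV(\phi)e_a)=2(n+8)V(\phi)$.

The number $I_m$ is the integral of the covariance of $\eta_i$ against a kernel $J_m$, the convolution of three copies of $G^m$ or of its reflection. By {\sf(ii)}, the difference $J_{M+1}-J_M$ is bounded and smooth at scale $L^M$. For $k\ge2$ its support fits in one period of the torus. The covariance of $\eta_i$ decays exponentially, so
$$
I_{M+1}-I_M=\Sigma_i\,(J_{M+1}-J_M)(0)+O(L^{-M}).
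$$
After rescaling, $\Psi^M$ converges to a kernel $\Psi^\infty$ at rate $(C/L)^M$; see Appendix \ref{AppScaling}. Let $\mathscr F$ be the Fourier transform, $w=(\omega,y)$ the frequency, and $\Xi=(1-\mathscr F\Psi^\infty)|1-\mathscr F\Psi^\infty|^2$. Up to an error $O(\sigma)$, the number $(J_{M+1}-J_M)(0)$ equals
$$
\int\mathscr FG\,|\mathscr FG|^2(w)\,\big(\Xi(Lw)-\Xi(w)\big)\frac{dw}{(2\pi)^5}
=\frac{\log L}{(2\pi)^5}\int_{|y|=1}\int_\bbR\mathscr FG\,|\mathscr FG|^2\,d\omega\,dy .
$$
This is Frullani's identity: the factor $\mathscr FG|\mathscr FG|^2$ is homogeneous of degree $-6$, and $\Xi$ goes from $0$ at the origin to $1$ at infinity. The right hand side is smooth in $\mcL_i$. For $\mcL_*$ it equals
$$
\frac{\log L}{8\pi^2}\int\frac1{(1+\omega^2)^2}\,\frac{d\omega}{2\pi}=\frac{\log L}{32\pi^2}.
$$
This proves \eqref{EqBeta}.

\Step{(iv) The noise.} The term of degree $3$ in $\eta_i$ of $\mcM(\widehat F_k)[0]$ is
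$$
\widehat\zeta=\widehat P(g*\widehat\eta)+\widehat\mcM^3(\widehat F^{[1]},\widehat F^{[1]},\widehat F^{[1]})[0]=\lambda_i\Psi^M*\big(V(X^{M+1})-V(X^M)\big).
$$
By \eqref{EqZeta} and \eqref{EqCompare},
$$
\zeta_k=\widehat\zeta+(\ell_k-\bbE\widehat P)(g*\widehat\eta)+O(\sigma^{7/2}).
$$
The error contributes $O(\sigma^{3/2})\|U\|_4$ to \eqref{EqSummable}. The middle term is a deterministic translation invariant operator applied to $g*\widehat\eta$. It contributes $0$, because $\int g=0$.

It remains to bound $\lambda_i\,\sfc\big(U,V(X^{M+1})-V(X^M)\big)$. Expand the moments of order four in cumulants. Each product of two covariances contains a factor $\sfc(U,X^m)$, which vanishes because $\int G^m=0$. The joint cumulant of $U$ and three copies of $\eta_i$ is $O(\sigma^{-1})\|U\|_4$, and decays exponentially in the diameter of the four points. It is integrated against three kernels, one of which is $G^{M+1}-G^M$. The result is at most of order
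$$
\sigma^{-1}\|U\|_4\,L^{-4M}\int(1+|z|)^{-8}dz .
$$
As $L^{-M}\le\sigma$, this is smaller than required.
\end{Dem}

\subsection{Uniform bounds and choice of the counterterms}

\begin{prop}\label{PropBounds}
For every admissible sequence, $(H_0)$ holds, and for all $k$
\begin{equation}\label{EqMarginalSmall}
|\mcL_k-\mcL_*|+|\Sigma_k-1|+\sfc(\eta_k^\sharp,\eta_k^\sharp)=O(\sigma_k^{1/2}).
\end{equation}
\end{prop}

\begin{Dem}
The noise $\eta_N$ is Gaussian, and $[\eta_N]_p\le C_L\sigma_N$ for every $p$, by the reduction to scalar variables given in Appendix \ref{AppScaling}. So $(H_N)$ holds for $\Lambda$ large. Assume $(H_k)$. The bounds on $\sfR_{k-1}$ and $\ell_{k-1}$ follow from \eqref{EqTree} and Lemma \ref{LemFirst}{\sf(d)}.

For $j\ge k$ we have $\Sigma_{j-1}-\Sigma_j=2\sfc(\eta_j,\zeta_j)+\sfc(\zeta_j,\zeta_j)$. Suppose that $i=j+M_j\le N$. Then $\eta_j=\Psi_{i,j}\eta_i+O(M_j\sigma_j^3)$, so this increment is $O(\sigma_j^{5/2})$ by \eqref{EqSummable}. The same argument applies to $\eta^\sharp$, which also satisfies \eqref{EqNoiseFlow}. There are at most $M_N$ other indices $j$, and for them the increments of the three quantities in \eqref{EqMarginalSmall} are $O(\sigma_N^2)$. Since $\sum_{j\ge k}\sigma_j^{5/2}=O(\sigma_k^{1/2})$, we get \eqref{EqMarginalSmall} at scale $k-1$. This gives the last two bounds of $(H_{k-1})$.

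We turn to the fluctuations, for which the constants must not depend on $n$. Take $p=p_{k-1}$, which is at most $p_j$ for $j\ge k$. With $i=\min(k+M_k,N)$,
\begin{equation}\label{EqNoiseSplit}
\eta_{k-1}=\Psi_{i,k-1}\eta_i+\sum_{j=k}^i\Psi_{j,k-1}\zeta_j .
\end{equation}
If $i=N$, the first term has norm at most $C[\eta_N]_p$. Otherwise Lemma \ref{LemNoise}{\sf(c)} bounds it by $C\sigma+CpL^{-M_k/4}\Lambda\sigma$, and $pL^{-M_k/4}\le\sigma^2$ for $L$ large. In both cases it is at most $\Lambda_1\sigma$, where $\Lambda_1\ge1$ depends only on $L$ and $\mathscr R$. By Lemmas \ref{LemNoise}{\sf(b)} and \ref{LemFirst}{\sf(b)}, the sum in \eqref{EqNoiseSplit} has norm at most
$$
C_L\delta^{-1/2}\sigma^2\big(\fn(M_k+1)+\sqrt p\big)\le C_L\delta\sigma .
$$
Finally, Lemmas \ref{LemS}{\sf(b)} and \ref{LemFirst}{\sf(b)} give
\begin{equation}\label{EqRestContracts}
[F'_{k-1}-\eta_{k-1}]_p\le CL^{-1/2}[F_k']_p+C_L\delta\sigma .
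\end{equation}
We fix $\Lambda=4\Lambda_1$, and then $\delta$ small. This closes the induction.
\end{Dem}

\begin{prop}\label{PropTuning}
For every $\eps\le1$ and $\rho\in\mathscr R$ there is an admissible sequence whose flow is exact. It satisfies $\lambda_N^{-1}=\lambda^{-1}+bN+O(1+N^{3/4})$.
\end{prop}

\begin{Dem}
In the variables $(\mu_k,\lambda_k^{-1})$ the admissible sequences form a compact convex set. Given one of them, run the flow and define a new sequence by $\mu_0^*=0$, $\lambda_0^*=\lambda$ and
$$
\mu_k^*=L^{-2}\mu^*_{k-1}-\dot\mu_k,\qquad\frac1{\lambda_k^*}=\frac1{\lambda^*_{k-1}}+\frac{\dot\lambda_k}{\lambda_k\lambda_{k-1}} .
$$
This map is continuous, since each of the $N$ steps of the flow is Lipschitz. By Lemma \ref{LemFirst}{\sf(c)}, the first and third conditions in \eqref{EqAdmissible} hold for the new sequence if $C_*$ is large. By \eqref{EqBeta} and \eqref{EqMarginalSmall}, the increment of $1/\lambda^*$ is $b+O(\sigma_k^{1/2})$. The exceptions are $k=1$ and the indices with $k+M_k>N$, where it is $O(1)$. This gives the second condition for $\lambda$ small, and the stated asymptotics. Brouwer's theorem provides a fixed point, and a fixed point satisfies \eqref{EqExact}.
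\end{Dem}

We choose any such sequence and set $\lambda_\eps=\lambda_N$ and $C_\eps=-L^{2N}\mu_N$. These constants have the behaviour stated in Theorem \ref{ThmMain1}.

\section{Convergence of the solutions}\label{SectionLimit}

\subsection{Convergence of the effective forces}

\begin{prop}\label{PropConvergence}
For each $k$, the operator $\mcL_k$ and the force $F_k$ of an exact flow converge as $\eps\to0$, the latter in the norm $[\cdot]_{p_k}$. The limit does not depend on $\rho$.
\end{prop}

\begin{Dem}
Consider two sequences of exact flows, built on the same $\xi$, with cut-offs tending to $0$ and arbitrary mollifiers. Write $\sfd X$ for the difference between the two values of a quantity $X$. In this proof, norms of differences are understood as upper limits along the sequence, at a fixed scale. Set
\begin{gather*}
\sfD=\sup_k\Big(|\sfd\mcL_k|+\nu_k^{-1}|\sfd\lambda_k|+\sfc(\sfd\eta_k,\sfd\eta_k)^{1/2}\Big),\\
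x=\sup_k\sigma_k^{-1}[\sfd F_k']_{p_k},\qquad y=\sup_k\|\sfd\overline F_k\|,\qquad E=x+y+\sfD .
\end{gather*}
These numbers are finite, and we must show that $E=0$. When a contracting recursion is run from scale $k'$ to scale $k$, the contribution of scale $k'$ disappears as $k'\to\infty$, thanks to the uniform bounds.

\Step{(i) The marginal parameters control the rest.} By the product rule of Lemma \ref{LemM}, the difference of the remainders in \eqref{EqMeanFirst} is $O(\sigma^2E)$. The differences of $\dot\mu,\dot\mcL$ and $\sigma^{-2}\dot\lambda$ are thus $O(\sigma^2E)$. We solve \eqref{EqExact} for the mass starting from $\mu_0=0$, and get $\sfd\mu_k=O(\sigma_k^2E)$. The contractions \eqref{EqLinearFlow} and \eqref{EqTree} give
$$
\sfd\ell_k=O(\sigma_k^2E),\qquad\sfd P_k=O(\sigma_k^2E),\qquad y=O(\sfD)+O(\sigma_0^2E).
$$
The truncation is Lipschitz, and it is the identity outside the rare events of Lemma \ref{LemFirst}{\sf(a)}. Hence $[\sfd\Theta F']_p\le C\sigma x$ and $\sfd(\Theta F'-F')=O(\sigma^{10}x)$. We repeat the proof of Lemma \ref{LemFirst}{\sf(b)} with the product rule. For $q>p/2$, the almost sure bound is applied to the factor that is not a difference. We get
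$$
\|\sfd\mcQ\|_q\le C_L\delta^{-1/2}\sigma^2(q+\fn)\,\bar x,\qquad[\sfd\mcM(\widetilde F)']_p\le C_L\delta\sigma\,\bar x,\qquad\bar x=x+O(y+\sfD+\sigma_0E).
$$
Now take differences in \eqref{EqNoiseSplit} and in the recursion behind \eqref{EqRestContracts}. Lemma \ref{LemNoise}{\sf(c)} gives $[\Psi_{i,k-1}\sfd\eta_i]_p\le C\sigma\sfD+C\sigma^3x$. The terms where the difference falls on $\Psi$ or $\mcS$ are $O(\sigma\sfD)$. Altogether
$$
x\le\big(CL^{-1/2}+C_L\delta\big)x+O(y+\sfD+\sigma_0E).
$$
The bracket is at most $\frac12$. So $E=O(\sfD)$ for $\lambda$ small.

\Step{(ii) Differences in Proposition \ref{PropOneLoop}.} The errors in Lemma \ref{LemFirst}{\sf(d)} and in the proof of Proposition \ref{PropOneLoop} are of five types:
\begin{itemize}
\item[--] Taylor remainders and multilinear terms from Lemma \ref{LemM};
\item[--] truncation errors;
\item[--] increments of $\mcL_j$ and $\lambda_j$ along the block;
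\item[--] the values of $\sfR_i$, $F_i'-\eta_i$ and $P_i$ at the start of the block;
\item[--] explicit integrals, multilinear in $\eta_i$, whose kernels and kernel bounds are Lipschitz in $\mcL_i$.
\end{itemize}
They are propagated by linear maps that are Lipschitz in $(F^\circ,\mcL)$, and by the contraction $\Gamma$. By {\sf(i)} and the product rule, the difference of each error satisfies the bound of that error multiplied by $O(\sfD)$. Therefore $\sfd\zeta_k=O(\sigma_k^3\sfD)$ and
\begin{equation}\label{EqSummableDiff}
\sfd\dot\mcL_k=O(\sigma_k^{5/2}\sfD),\qquad\sfc(\Psi_{i,k}U,\sfd\zeta_k)=O(\sigma_k^{3/2}\sfD)\|U\|_4 ,
\end{equation}
and the difference of the errors in \eqref{EqBeta} is $O(\sigma_k^{1/2}\sfD)$. The choice of the operators in $\Psi_{i,k}$ has no effect inside $\sfc$.

\Step{(iii) The marginal parameters agree.} We argue as in Proposition \ref{PropBounds}, using \eqref{EqSummable} and \eqref{EqSummableDiff} with $U=\eta_i$ and $U=\sfd\eta_i$. The increments in $k$ of $\sfd\mcL_k$ and $\sfd\Sigma_k$ are $O(\sigma_k^{5/2}\sfD)$. The increments of $\sfc(\sfd\eta_k,\sfd\eta_k)$ are $O(\sigma_k^{5/2}\sfD^2)$.

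These three quantities tend to $0$ as $k\to\infty$, by \eqref{EqMarginalSmall}. For the third one, note that the Gaussian parts $\Psi_{N,k}\eta_N$ of the two flows are convolutions of $\xi$ with kernels of integral one. Their difference is null for $\sfc$, so $\sfc(\sfd\eta,\sfd\eta)=\sfc(\sfd\eta^\sharp,\sfd\eta^\sharp)$. Summing the increments from infinity gives
$$
|\sfd\mcL_k|+|\sfd\Sigma_k|=O(\sigma_0^{1/2}\sfD),\qquad\sfc(\sfd\eta_k,\sfd\eta_k)=O(\sigma_0^{1/2}\sfD^2).
$$
By \eqref{EqExact} and \eqref{EqBeta}, the increments of $\sfd(\lambda_k^{-1})$ are then $O(\sigma_0^{1/2}\sfD)$ for $k\ge2$. The first increment is $O(\sfD)$, and $\sfd\lambda_0=0$. Hence
$$
\nu_k^{-1}|\sfd\lambda_k|=O\big(\nu_k(1+k\sigma_0^{1/2})\sfD\big)=O(\sigma_0^{1/2}\sfD).
$$
We have shown that $\sfD=O(\sigma_0^{1/4}\sfD)$. For $\lambda$ small this forces $\sfD=0$, and then $E=0$.
\end{Dem}

\subsection{The Cauchy problem}\label{SubsectionCauchy}

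We now switch the noise on at time $0$ and keep the constants found above. Define functionals $F_k^+$ on $\mcC_0^{5/2}$ as follows. The force $F_N^+$ is $F_N$ with $\xi$ replaced by $\mathbf 1_{t>0}\xi$, and
$$
F^+_{k-1}-\mcS\big(F_k^++\mcM(\widetilde F_k^+)\big)=F_{k-1}-\mcS\big(F_k+\mcM(\widetilde F_k)\big).
$$
The right hand side is deterministic and local, with value $-\dot\mcL_k\phi$. The truncation $\widetilde F^+$ is given by \eqref{EqClip}, where we use inside $\vartheta$ the larger of the local norms of $(F^+)'^{(r)}$ and $F'^{(r)}$. By induction, $F_k^+$ vanishes for $t\le0$, and its component of index $r$ agrees with that of $F_k$ for $t>r^2$.

\begin{lem}\label{LemPlus}
One has $\overline{F_k^+}-\overline F_k=O(\sigma_k^2)$ and $[(F_k^+)']_{p_k}\le C_L\sigma_k$. Lemma \ref{LemFirst}{\sf(a)} and Proposition \ref{PropConvergence} hold for $F^+_k$.
\end{lem}

\begin{Dem}
Let $\chi_+(t)$ be smooth, equal to $0$ for $t\le0$ and to $1$ for $t\ge1$. The functionals
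$$
K_k=\overline{F_k^+}-\overline F_k,\qquad K_k^\flat=(F_k^+)'-\chi_+F_k'
$$
satisfy the assumptions of Lemma \ref{LemS}{\sf(c)}. For $K_k$ this uses causality and the fact that both means vanish at $\phi=0$. We have
\begin{align*}
K_{k-1}&=\mcS K_k+\mcS\,\bbE\big(\mcM(\widetilde F_k^+)-\mcM(\widetilde F_k)\big),\\
(F_{k-1}^+)'&=\mcS(\chi_+F_k')+\mcS K_k^\flat+\mcS\,\mcM(\widetilde F_k^+)'.
\end{align*}
Assume that the bounds hold at scale $k$. The proofs of Lemma \ref{Lem{First}}{\sf(a)} and {\sf(b)} then apply to $F_k^+$, with $H=\widetilde F_k^+-F_k^\circ$. We obtain
\begin{align*}
\|K_{k-1}\|&\le(CL^{-1/2}+C_L\delta)\|K_k\|+O(\sigma^2),\\
[(F^+_{k-1})']_p&\le C[F_k']_p+CL^{-1/2}[(F_k^+)']_p+C_L\delta\sigma .
\end{align*}
This closes the induction, after decreasing $\delta$ if necessary.

For the convergence, take differences in the same two recursions. Let $y^+$ and $x^+$ be the analogues of $y$ and $x$ for $F^+$. The stationary terms drop out by Proposition \ref{PropConvergence}, and we are left with $y^+\le\frac12y^++O(\sigma_0^2x^+)$ and $x^+\le\frac12x^++O(y^+)$. So both numbers vanish.
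\end{Dem}

\begin{Dem}[of Theorem \ref{ThmMain1}]
Fix $j\ge0$. The \emph{window} is the set $\{t\le L^{-2j}\}$, seen at whichever scale is in use. At scale $j$ it is $\{t\le1\}$.

\Step{(i) Construction.} Let $G_j^\flat$ be the fundamental solution of $\mcL_j$, cut off in time after $t=2$. Define periodic fields in $\mcC_0^{5/2}$ by
\begin{equation}\label{EqDescent}
\phi_j=G_j^\flat*f_j,\qquad\phi_k=(\phi_{k-1})_L+g_k*f_k\quad(j<k\le N),\qquad f_k=\widetilde F_k^+[\phi_k].
\end{equation}
Since $\|\widetilde F_k^+\|\le C\delta$, each of these equations is a contraction on a ball of radius $1/(4\sigma_k)$, for every realisation of the noise. We have $\|f_k\|_{\mcC^{1/2}}\le C\delta/\sigma_k$.

Suppose that the truncation is inactive in the window, at all scales $k\ge j$. We claim that $\mcL_k\phi_k=f_k$ in the window. This is clear for $k=j$. Assume it at scale $k-1$. By the definition of $\mcM$, we have $f_k=(F_k^++\mcM(\widetilde F_k^+))[(\phi_{k-1})_L]$ in the window. As the flow is exact,
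$$
L^3(\psi*f_k)(L\,\cdot)=f_{k-1}+\dot\mcL_k\phi_{k-1}=\mcL_k\phi_{k-1}.
$$
So $\mcL_k(\phi_{k-1})_L=\psi*f_k$, while $\mcL_k(g_k*f_k)=f_k-\psi*f_k$. This proves the claim. For $k=N$ it says that $\phi_N$, in the original units, solves \eqref{EqMain} in the window. By uniqueness of classical solutions it equals $\phi_\eps$ there.

\Step{(ii) Convergence of the truncated solutions.} In the original units, $\phi_N$ is the sum \eqref{EqRepresentation} stopped at $N$, with $\widetilde F_k^+$ in place of $F_k$. The term of index $k$ is bounded by $C_LL^k/\sigma_k$. Since $g_k$ annihilates the polynomials of degree at most $2$, we gain a factor $C_L(L^{-k}/l)^3$ when we test this term at a scale $l\ge L^{-k}$. Its norm in $\mcC^{-1-\kappa}$ is thus at most $C_LL^{-\kappa k}/\sigma_k$ for $\kappa\le2$. This bound is summable and does not depend on $\eps$.

For fixed $k$, the operator $\mcL_k$ converges, and by Lemma \ref{LemPlus} the force $\widetilde F_k^+$ converges in probability, uniformly in the window. All the maps in \eqref{EqDescent} are causal, so each term of the sum converges in probability in the window. Hence $\phi_N$ converges in probability in $\mcC^{-1-\kappa}$, and the limit does not depend on $\rho$.

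\Step{(iii) The truncation is eventually inactive.} Let $\Omega_j$ be the event on which the limit flows satisfy
$$
|F_k'^{(r)}|_z\vee|(F_k^+)'^{(r)}|_z\le\tfrac12\delta e^{-3r/4},
$$
for all $k\ge j$, all $r$, and all $z$ within distance $1$ of the part $\{t\ge0\}$ of the window. These events increase with $j$. At scale $k$ this region is covered by $CL^{6k}$ unit balls. By Lemma \ref{LemFirst}{\sf(a)}, which passes to the limit,
$$
\bbP(\Omega_j^c)\le C\sum_{k\ge j}L^{6k}e^{-p_k/2},\qquad p_k\ge\delta^4(\lambda^{-1}+bk)-2 .
$$
Recall that $L$ and $\delta$ were chosen independently of $n$. We now choose $n_0$ so large that $n_0+8\ge224\pi^2\delta^{-4}$, which gives $\delta^4b\ge14\log L$. Then
$$
\bbP(\Omega_j^c)\le CL^{-j}e^{-\delta^4/(2\lambda)}.
$$
Set $\tau=L^{-2j}$ for the first $j$ such that $\Omega_j$ holds. This time is almost surely positive and satisfies {\sf(3)}.

Finally, the probability that $\Omega_j$ holds while the truncation at cut-off $\eps$ is active somewhere in the window tends to $0$. For the scales $k\le k'$ this follows from the convergence of the forces and the margin $\frac12$. The scales $k>k'$ contribute at most $CL^{-k'}$, uniformly in $\eps$. With {\sf(i)} and {\sf(ii)}, this proves {\sf(1)} and {\sf(2)} on each event $\{\tau=L^{-2j}\}$.
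\end{Dem}

\subsection{The limit is not Gaussian}

\begin{Dem}[of Theorem \ref{ThmMain2}]
We use \eqref{EqDescent} with $j=0$ and with the limit flow, on the event $\{\tau=1\}$. All norms are taken in the window.

\Step{(1)} Let $\omega_k=\sigma_k^{-1}\sum_r\sup_z|(F_k^+)'^{(r)}|_z$. We have $\bbE\,\omega_k^{14}=O(L^{6k})$, so the variable $\omega=\sup_kL^{-k/2}\omega_k$ is bounded in probability as $\lambda\to0$. Since $\|f_k\|\le C\omega_k+C\delta\|\phi_k\|$, we get from \eqref{EqDescent}
$$
\|\phi_k\|+\|f_k\|\le C_L\,\omega L^{k/2}.
$$
By the cancellations of $g_k$, the terms of index larger than $k$ contribute $O(\omega L^{-k})$ to $Z$.

Now fix $k$ and let $\lambda\to0$. Then $\mcL_k\to\mcL_*$. Also $f_k-F_k^+[0]\to0$ in probability, because the linear part of $\overline{F_k^+}$ is $O(\sigma_k^2)$ and $\phi_k$ stays bounded in a ball whose radius diverges. Test the equation $\mcL_k\phi_k=f_k$ against $h$, in the original units. We find that the contribution of $\phi_k$ to $Z$ is the integral of $h$ against the first component of $F_k^+[0]$, up to an error that tends to $0$.

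As $h$ vanishes near $t=0$, we can replace $F_k^+[0]$ by $\eta_k$, at a cost that tends to $0$ as $k\to\infty$. The part $\eta_k^\sharp$ tends to $0$ with $\lambda$, by \eqref{EqMarginalSmall}, Lemma \ref{LemNoise}{\sf(c)} and the analogue of \eqref{EqNoiseSplit}. The other part is $\xi$ convolved with a kernel of integral one at scale $L^{-k}$. We conclude by letting $k\to\infty$.

\Step{(2)} Let $f=s\lambda^{-1/2}h\,e_1$, where $e_1$ is the first basis vector. For $s$ small, $\|f\|_{\mcC^{1/2}}\le\delta/\sigma_0$. Replace the first equation of \eqref{EqDescent} by $\phi_0=G_0^\flat*(f_0+\rho_\eps*f)$. The extra force passes unchanged through step {\sf(i)} of the previous proof. We thus obtain on $\{\tau=1\}$ a limit $\phi^f$ of the solutions of \eqref{EqMain} driven by $\xi+f$. By the Cameron--Martin formula and the Cauchy--Schwarz inequality,
$$
\bbP\big(\tau(\xi+f)<1\big)\le\bbP(\tau<1)^{1/2}\,e^{s^2v/(2\lambda)} .
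$$
This tends to $0$ with $\lambda$ if $s$ is small. So $\phi^f=\phi(\xi+f)$ with probability tending to one.

Let $u$ solve $u'=u^3+sh$ with $u(0)=0$. We claim that $\lambda^{1/2}\phi^f\to ue_1$ in probability. Consider the flow without noise, started from $\lambda V$ and $\mcL_*$ at a fixed scale $N'$. It is exact, so the same construction applied to it gives $\lambda^{-1/2}ue_1$. As $\lambda\to0$ at fixed $k$, we have $\lambda_k/\lambda\to1$ and $\mcL_k\to\mcL_*$, and $\widetilde F_k^+-F_k^\circ$ tends to $0$ in probability. By \eqref{EqTree}, the force $F_k^\circ$ is in the limit within $C4^{k-N'}$ of the force without noise. After multiplication by $\lambda^{1/2}$, the tails of the two series \eqref{EqRepresentation} are uniformly small. The claim follows by letting $N'\to\infty$.

Since $u\ge0$, we have $-\int h'u=sv+\int hu^3>s'v$ for some $s'>s$. Let $A$ be the event in {\sf(2)}. We have shown that $\xi+f$ belongs to $A$ with probability tending to one. By the Cameron--Martin formula,
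$$
\bbP(A)=\bbE\Big[\mathbf 1_A(\xi+f)\,e^{-\langle\xi,f\rangle-\|f\|_{L^2}^2/2}\Big]\ge\exp\Big(-\frac{s^2v}{2\lambda}-O(\lambda^{-1/2})\Big).
$$

To conclude, suppose that along a sequence $\lambda\to0$ a Gaussian variable coincides with $Z$ on $\{\tau=1\}$. By {\sf(1)}, its mean tends to $0$ and its variance tends to $v$. Then $\limsup\lambda\log\bbP(A)\le-s'^2v/2$, which contradicts {\sf(2)}.
\end{Dem}

\appendix

\section{Sums of independent variables}\label{AppSums}

Let $X_1,\dots,X_m$ be independent centred real variables with sum $S$, and let $q$ be even. Then
\begin{align}
\|S\|_{L^q}&\le Ca\sqrt{mq}&&\text{if }\|X_i\|_{L^{q'}}\le a\sqrt{q'}\text{ for even }q'\le q,\label{EqHoeffding}\\
\|S\|_{L^q}&\le Ca\big(\fn\sqrt{mq}+q\big)&&\text{if }\|X_i\|_{L^{q'}}\le a(q'+\fn)\text{ for even }q'\le q.\label{EqBernstein}
\end{align}
To see this, symmetrise and expand the power $q$. Compare term by term with a sum of Gaussian variables in the first case. In the second case, compare with a sum of variables $\pm Ca(\fn+E_i)$, where the $E_i$ are standard exponential variables. We also use Rosenthal's inequality in the form given by \cite[Theorem 4.1]{Pi}:
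\begin{equation}\label{EqRosenthal}
\|S\|_{L^q}\le C\sqrt{mq}\,\max_i\|X_i\|_{L^2}+Cq\,m^{1/q}\max_i\|X_i\|_{L^q}.
\end{equation}

Let now $X$ take values in a normed space of real dimension at most $\fn$. The dual unit ball has a $\frac12$-net with at most $5^{\fn}$ points. So for $q\ge\fn$
\begin{equation}\label{EqNet}
\big\||X|\big\|_{L^q}\le10\sup_\theta\|\theta(X)\|_{L^q}.
\end{equation}
Bounds on the scalar variables $\theta(X)$ therefore give bounds on $[X]_p$, with absolute constants.

Let $X(z)$ be a centred random field of range $r$ with values in such a space. Let $|\varphi|\le1$ be supported in a ball whose radius $R\ge1$ is at most a fixed multiple of the period. Cut that ball into $m\le C\max(1,R/r)^6$ cubes of side $r$. They fall into a bounded number of classes, each made of cubes on which $X$ is independent. By \eqref{EqHoeffding} and \eqref{EqNet},
\begin{equation}\label{EqAveraging}
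\Big[R^{-3}\!\int\varphi X\Big]_p\le Cr^3\sup_z[X(z)]_p .
\end{equation}
For a real field and $q\ge4$, the inequalities \eqref{EqBernstein} and \eqref{EqRosenthal} bound the $L^q$ norm of $R^{-3}\int\varphi X$ respectively by
\begin{equation}\label{EqAveraging2}
Cr^6a\big(\fn\sqrt q+qR^{-3}\big)\qquad\text{and}\qquad Cr^6\sup_z\big(\sqrt q\,\|X(z)\|_{L^2}+qR^{-3/2}\|X(z)\|_{L^q}\big).
\end{equation}
For $q=2$ the first term of each bound is enough.

\section{Scaling estimates}\label{AppScaling}

After $m$ applications of $\mcS$, the component of index $r$ has index at most $4+r/L^m$. It has index $2$ if $m\ge2$ and $r\le L^{m-1}$. Since $\mcS$ takes the weight $e^{r/4}$ to the weight $e^r$, any power of $r$ in the estimates below is absorbed. We may therefore work with one component of range $r$.

\begin{Dem}[of Lemma \ref{LemNoise}]
With $R=L^m$ we have
$$
\Psi_{i,k}U(z)=R^{-3}\int\Psi(z-z'/R)\,U(z')\,dz',
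$$
where $\Psi$ is the convolution of kernels $\psi^1$ taken at the scales $1,L^{-1},\dots,L^{1-m}$. It has integral one and is supported in $B(0,2)$. Its derivatives of a given order are at most $C^m$. Adding one more factor, of integral one and at scale $L^{-m}$, changes them by at most $C(C/L)^m$. For $L$ large they are therefore bounded uniformly in $m$, and they converge at that rate when the operator is constant. The same telescopic sum shows that they are Lipschitz in the operators.

By Sobolev embedding, the restriction of $\Psi_{i,k}U$ to $B(z,1)$ is the image by a bounded linear map of finitely many of its derivatives, integrated over $B(z,2)$. So it is enough to bound these $\mathbb C^n$-valued derivatives at one point. By \eqref{EqNet}, it is enough to bound their scalar projections. Now {\sf(a)} follows from \eqref{EqAveraging}, and {\sf(b)} from the first bound in \eqref{EqAveraging2}.

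For {\sf(c)}, split the $m$ steps into a first block of $m_1=\lceil m/2\rceil$ steps and a second block. Let $U_1$ be the result of the first block. Its components of index larger than $2$ come from $r>L^{m_1-1}$, and have total norm at most $CL^{-m}[U]_p$. The kernel $\Psi$ is Lipschitz and the covariance of $U$ decays exponentially. So any scalar projection of $U_1(z)$ has variance at most
$$
C\,\sfc(U,U)+CL^{-m_1}\sigma^{-2}[U]_p^2 .
$$
It remains to apply the second bound in \eqref{EqAveraging2} to $U_1^{(2)}$ and the second block.
\end{Dem}

\begin{Dem}[of Lemma \ref{LemS}]
Rescale the fields so that $\sigma=1$. Expand $K[\phi_L]$ to third order in its argument; the remainder is of relative size $L^{-4}$. In the terms of order $1$, $2$ and $3$, evaluated at a given point, replace $\phi_L$ by its Taylor polynomial at that point, of degree $2$, $1$ and $0$ respectively. These polynomials are cut off beyond the range of $K$. A derivative of degree $d$ of $\phi_L$ has size $L^{-1-d}$, so
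\begin{equation}\label{EqTaylor}
L^3K[\phi_L](Lz)=L^3K[0](Lz)+\sum_\Pi L^{s(\Pi)}X_\Pi(Lz)\,\Pi[\phi](z)+\mathcal E(z).
\end{equation}
The monomials $\Pi$ and their exponents are
$$
s=2:\ \phi;\qquad s=1:\ \partial_i\phi,\ \phi^{\otimes2};\qquad s=0:\ \partial_t\phi,\ \partial_i\partial_j\phi,\ \phi\otimes\partial_i\phi,\ \phi^{\otimes3}.
$$
The coefficient $X_\Pi(z)$ is a multilinear map on $\mathbb C^n$ of order at most $3$, so it lives in a space of real dimension at most $\fn$. It is a linear function of $K$, of operator norm at most $Cr^2|K|_z$. The remainder $\mathcal E(z)$ is also linear in $K$, and is at most $Cr^4L^{-1/2}|K|_{Lz}$. We obtain $\mcS K$ by convolving \eqref{EqTaylor} with $\psi^1$.

{\sf(a)} Under the assumptions, all the terms of \eqref{EqTaylor} other than $\mathcal E$ vanish.

{\sf(b)} The first term of \eqref{EqTaylor} is covered by Lemma \ref{LemNoise}{\sf(a)}. For the others we must integrate the centred field $X_\Pi(L\,\cdot)$ against test functions $\varphi=\partial^\alpha\psi^1(z-\cdot)\,\Pi[\phi]$, uniformly in $\phi$ and in $z$ in a unit ball. These functions are bounded in $\mcC^{s+1/2}$, the tensors carrying the projective norm.

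On each dyadic parabolic cube of side $2^{-l}\ge L^{-1}$, approximate $\varphi$ by its Taylor polynomial of degree $s$. The polynomials attached to a cube and to its parent differ on that cube by at most $C2^{-l(s+1/2)}$. The error left at the last generation is at most $CL^{-s-1/2}$. By \eqref{EqAveraging}, the average of $X_\Pi(L\,\cdot)$ over a cube of side $2^{-l}$, against a normalised monomial, has $[\cdot]_p$-norm at most $Cr^5(2^l/L)^3[K]_p$. These averages do not depend on $\phi$. As $s+\frac12<3$, the total is at most
$$
Cr^5[K]_p\,L^s\Big(L^{-s-1/2}+\sum_{2^l\le L}2^{-l(s+1/2)}(2^l/L)^3\Big)\le Cr^5L^{-1/2}[K]_p .
$$

{\sf(c)} A field of $\mcC_0^{5/2}$ vanishes to order $5/2$ at $t=0$. So $\phi_L$, cut off to $\{t\le4r^2\}$, has norm at most $Cr^{5/2}L^{-7/2}$. By Schwarz's lemma,
$$
L^3\big|K[\phi_L]-K[0]\big|\le Cr^{5/2}L^{-1/2}|K|_z
$$
near each point $z$. The noise $K[0]$ is supported in a layer that meets only $Cr^2L^4$ of the unit cubes in a ball of radius $3L$. The proof of \eqref{EqAveraging} then gives $[\mcS K[0]]_p\le Cr^6L^{-1}[K]_p$.
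\end{Dem}

\end{document}
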